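\documentclass[12pt,a4paper]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amssymb,parskip,hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Ho}{\mathbb{H}}
\newcommand{\ve}{\varepsilon}
\newcommand{\vp}{\varphi}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\title[The Payne--P\'olya--Weinberger conjecture for all gaps]
{The Payne--P\'olya--Weinberger conjecture for all eigenvalue gaps in $\R^2$ and $\Ho^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the Dirichlet eigenvalues of a bounded domain in the Euclidean or hyperbolic plane satisfy $\lambda_{m+1}/\lambda_m\le j_{1,1}^2/j_{0,1}^2$ for every $m\geq1$. The constant is optimal for each $m$. In $\R^2$ this is the conjecture of Payne, P\'olya and Weinberger, which was known for $m\le3$. The method also gives the sharp upper bound for the fundamental gap on Cartan--Hadamard manifolds of every dimension.
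\end{abstract}

\section{Introduction}

Let $\Omega$ be a bounded open set in a Riemannian manifold, and let $0<\lambda_1\le\lambda_2\le\cdots$ be the eigenvalues of $-\Delta$ on $\Omega$ with Dirichlet boundary conditions, repeated according to multiplicity. We study the \emph{gaps}
\[
\lambda_{m+1}-\lambda_m,\qquad m\ge1,
\]
the first of which is the fundamental gap.

The question of how small a gap can be is now well understood. Andrews and Clutterbuck \cite{AC} proved that $\lambda_2-\lambda_1\ge3\pi^2/D^2$ for convex domains of diameter $D$ in $\R^n$. Bourni, Clutterbuck, Nguyen, Stancu, Wei and Wheeler \cite{BCNSWW} showed that in $\Ho^n$ the fundamental gap of a convex domain of given diameter can be arbitrarily small, and Khan and Nguyen \cite{KN} extended this phenomenon to variable curvature. A lower bound returns for horoconvex domains; see \cite{DENW} and the references there.

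The question of how large a gap can be is older. Payne, P\'olya and Weinberger \cite{PPW1,PPW2} proved that $\lambda_{m+1}\le3\lambda_m$ for plane domains. They conjectured that, for every $m$, the constant $3$ can be replaced by the value of $\lambda_2/\lambda_1$ for a disc,
\[
\Lambda:=\frac{j_{1,1}^2}{j_{0,1}^2}=2.5387\ldots,
\]
where $j_{\nu,i}$ is the $i$th positive zero of the Bessel function $J_\nu$. Ashbaugh and Benguria proved the case $m=1$ in all dimensions \cite{AB1,AB2}. They obtained the cases $m=2,3$ by applying their argument on the two nodal domains of a second eigenfunction \cite{AB3}. To our knowledge the conjecture has remained open for every $m\ge4$; see \cite{Ash} and \cite[Chapter 6]{Hen}. The universal inequalities of Hile--Protter \cite{HP} and Yang (see \cite{CY}) hold for all $m$, but they give the constant $3$ when $\lambda_1,\dots,\lambda_m$ coincide. The domains of \cite{BCNSWW} show that in $\Ho^2$ even convexity does not keep the low eigenvalues from clustering.

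Our main result proves the conjecture, in both geometries.

\begin{theorem}\label{thm:main}
Let $\Omega$ be a bounded open subset of $\R^2$ or of $\Ho^2$. Then
\[
\lambda_{m+1}(\Omega)\le\frac{j_{1,1}^2}{j_{0,1}^2}\,\lambda_m(\Omega)\qquad\text{for every }m\ge1.
\]
If $\Omega$ is connected, the inequality is strict unless $m=1$ and $\Omega$ is a Euclidean disc up to a set of zero capacity.
\end{theorem}

The constant cannot be lowered for any $m$. A union of $m$ disjoint equal discs in $\R^2$ gives equality. Joining the discs by thin necks gives connected domains that come arbitrarily close to equality, and small discs do the same in $\Ho^2$.

For the fundamental gap in $\Ho^n$, Benguria and Linde \cite{BL} proved that $\lambda_2(\Omega)\le\lambda_2(B)$, where $B$ is a geodesic ball with $\lambda_1(B)=\lambda_1(\Omega)$. Edelen \cite{Ed} treated variable curvature. His estimate assumes an isoperimetric inequality and contains a factor depending on the diameter and on a lower Ricci bound. The simplest case of our method removes both.

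\begin{theorem}\label{thm:hadamard}
Let $M$ be a complete simply connected manifold of dimension $n\ge2$ with sectional curvature at most $-\kappa^2$, where $\kappa\ge0$. Let $\Omega\subset M$ be a bounded domain, and let $B$ be a ball in the simply connected $n$-dimensional space of constant curvature $-\kappa^2$ with $\lambda_1(B)=\lambda_1(\Omega)$. Then $\lambda_2(\Omega)\le\lambda_2(B)$.
\end{theorem}

We do not prove the analogue of Theorem \ref{thm:main} for all $m$ in dimensions $n\geq3$, nor the comparison with hyperbolic balls for $m\ge2$.

Our work builds on that of Ashbaugh and Benguria. The radial profile of the test function is theirs, and so is the idea of studying it through the product formula for Bessel functions. The choice of center extends Weinberger's topological argument \cite{We} from a vector to a determinant. Their proof also uses rearrangement and Chiti's comparison theorem \cite{Ch}, which apply to a single eigenfunction. We replace that step by an inequality between quadratic forms, Proposition \ref{prop:form}, which can be applied to a linear combination of eigenfunctions.

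The paper is organized as follows. We work in $\R^2$ first. Section \ref{sec:test} introduces the test function, and Section \ref{sec:sketch} reduces Theorem \ref{thm:main} to two propositions. The first is proved in Section \ref{sec:center}. Section \ref{sec:shape} contains the estimates on the radial profile, and Section \ref{sec:rayleigh} uses them to prove the second. Section \ref{sec:heuristic} explains the mechanism informally. The hyperbolic plane is treated in Section \ref{sec:hyperbolic}, and Theorem \ref{thm:hadamard} is proved in Section \ref{sec:higher}.

\section{The test function}\label{sec:test}

Set $\alpha=j_{0,1}=2.4048\ldots$ and $\beta=j_{1,1}=3.8317\ldots$, so that $\Lambda=\beta^2/\alpha^2$. The disc of radius $\alpha$ has first eigenvalue $1$, with eigenfunction $J_0(r)$, and second eigenvalue $\Lambda$, with eigenfunctions $J_1(\beta r/\alpha)e^{\pm i\theta}$. Here $(r,\theta)$ are polar coordinates. Define
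\[
g(r)=\begin{cases} c\,\dfrac{J_1(\beta r/\alpha)}{J_0(r)} & \text{for }0\le r<\alpha,\\[2mm] 1&\text{for } r\ge\alpha,\end{cases}
\qquad\qquad G=g(r)e^{i\theta},
\]
where $c>0$ is chosen to make $g$ continuous.

Both $y=J_0(r)$ and $y=J_1(\beta r/\alpha)$ have a simple zero at $\alpha$, and Bessel's equation gives $y''(\alpha)=-y'(\alpha)/\alpha$ for each of them. Their quotient is therefore smooth on $[0,\alpha]$, and
\begin{equation}\label{eq:g-ends}
g(0)=0,\qquad g'(\alpha)=0.
\end{equation}
In particular $G$ is a bounded Lipschitz function on $\R^2$ that vanishes only at the origin. Bessel's equation also gives
\begin{equation}\label{eq:g-ode}
g''+\frac{g'}{r}+2\frac{J_0'}{J_0}g'+\Big(\Lambda-1-\frac1{r^2}\Big)g=0\qquad\text{on }(0,\alpha).
\end{equation}

For a real or complex function $f\in H^1(\R^2)$ we write
\[
E_\lambda(f)=\int_{\R^2}|\nabla f|^2-\lambda|f|^2 .
\]
Functions in $H^1_0(\Omega)$ are extended by zero.

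\section{Sketch of the proof of Theorem \ref{thm:main} in $\R^2$}\label{sec:sketch}

We rescale $\Omega$ so that $\lambda_m=1$. Let $u_1,\dots,u_m$ be real orthonormal eigenfunctions for $\lambda_1,\dots,\lambda_m$, and let $\mathcal V$ be their span over $\C$.

\subsection*{Orthogonality}
A test function for $\lambda_{m+1}$ must satisfy $m$ orthogonality conditions. We meet them by choosing the center of $G$ together with an element of $\mathcal V$.

\begin{prop}\label{prop:center}
There are $a\in\R^2$ and $v\in\mathcal V\setminus\{0\}$ such that $G(\cdot-a)\,v$ is orthogonal to $\mathcal V$ in $L^2$.
\end{prop}

\subsection*{The inequality between quadratic forms}
The function $v$ is in general neither real nor an eigenfunction. We therefore need an estimate that uses no equation.

\begin{prop}\label{prop:form}
Let $v=v_1+iv_2$, where $v_1,v_2\in H^1(\R^2)$ are real and $v_2$ has mean zero on the circle $r=\alpha$. Then
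\begin{equation}\label{eq:form}
E_\Lambda(Gv)\le E_1(v_1)+\frac94\,E_1(v_2)-\frac1{100}\int_{r>\alpha}|v|^2 .
\end{equation}
\end{prop}

\subsection*{Upper bound on the gap}
The two propositions imply the theorem as follows. Take $a$ and $v$ from Proposition \ref{prop:center}, and translate so that $a=0$. After multiplying $v$ by a complex number of modulus one, we may assume that its mean on the circle $r=\alpha$ is real. Then Proposition \ref{prop:form} applies.

Each of $v_1,v_2$ is a linear combination of $u_1,\dots,u_m$, so $E_1(v_1)\le0$ and $E_1(v_2)\le0$. The function $Gv$ is a nonzero element of $H^1_0(\Omega)$ orthogonal to $\mathcal V$. Hence
\begin{equation}\label{eq:conclusion}
(\lambda_{m+1}-\Lambda)\int|Gv|^2\le E_\Lambda(Gv)\le-\frac1{100}\int_{r>\alpha}|v|^2\le0,
\end{equation}
and $\lambda_{m+1}\le\Lambda=\Lambda\lambda_m$.

Suppose that $\Omega$ is connected and that equality holds. By \eqref{eq:conclusion}, $v$ vanishes for $r>\alpha$. Since $v$ is real analytic in $\Omega$ and not identically zero, $\Omega$ lies in the disc $B_\alpha=\{r<\alpha\}$. Thus $\lambda_1(\Omega)\ge\lambda_1(B_\alpha)=1=\lambda_m(\Omega)$. The first eigenvalue is simple, so $m=1$. Moreover $u_1$ minimizes the Rayleigh quotient of $B_\alpha$, so it is a multiple of $J_0(r)$. This function is positive in $B_\alpha$, and therefore $B_\alpha\setminus\Omega$ has zero capacity.

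\section{The choice of the center}\label{sec:center}

\begin{proof}[Proof of Proposition \ref{prop:center}]
Identify $\R^2$ with $\C$, and consider the complex $m\times m$ matrix
\[
A(a)=\Big(\int_\Omega G(x-a)\,u_k(x)u_l(x)\,dx\Big)_{k,l=1}^m .
\]
It depends continuously on $a$. We need a point at which it is singular, since a vector in its kernel gives the coefficients of $v$.

If $|a|$ is large, then $G(x-a)=(x-a)/|x-a|$ on $\Omega$, and $|G(x-a)+a/|a||\le\frac12$ there. The $u_k$ are orthonormal, so in the operator norm
\[
\Big\|A(a)+\frac a{|a|}I\Big\|\le\frac12 .
\]
On a large circle, $A(a)$ is thus homotopic to $-(a/|a|)I$ through invertible matrices. It follows that $\det A$ has winding number $m\neq0$ on that circle, and so it vanishes somewhere inside.
\end{proof}

\section{The shape of $g$}\label{sec:shape}

In this section $0<r<\alpha$, and $\sigma=r^2/\alpha^2\in(0,1)$. We use the classical formulas
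\begin{equation}\label{eq:products}
J_0(r)=\prod_{i\ge1}\Big(1-\frac{r^2}{j_{0,i}^2}\Big),\qquad
J_1(r)=\frac r2\prod_{i\ge1}\Big(1-\frac{r^2}{j_{1,i}^2}\Big),
\end{equation}
the interlacing $j_{0,i}<j_{1,i}<j_{0,i+1}$, and the value $j_{0,2}=5.5200\ldots$; see \cite[Chapter XV]{Wa}.

\subsection{A lower bound on $g'$ and an upper bound on $g$}

\begin{lemma}\label{lem:g}
We have
\[
\frac{rg'}g\ge(1-\sigma)\Big(1+\frac\sigma5\Big)\qquad\text{and}\qquad g^2\le\frac{4\sigma}{(1+\sigma)^2}.
\]
In particular $g$ is increasing and $0\le g\le1$.
\end{lemma}

\begin{proof}
Put $a_i=j_{0,i}^2/\alpha^2$ and $b_i=j_{1,i}^2/\beta^2$, so that $a_1=b_1=1$. The function $y=\sqrt r J_0(r)$ solves $y''+(1+\frac1{4r^2})y=0$. By Sturm comparison, consecutive zeros of $J_0$ are less than $\pi$ apart. For $i\ge2$ this gives
\[
\frac{j_{1,i}}{j_{0,i}}<\frac{j_{0,i+1}}{j_{0,i}}<1+\frac\pi{j_{0,2}}<1.57<\frac\beta\alpha,
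\]
and hence $1<b_i<a_i$.

By \eqref{eq:products}, $g$ is a constant multiple of $r\prod_{i\ge2}(1-\sigma/b_i)/(1-\sigma/a_i)$. Therefore
\[
\frac{rg'}g=1-\sum_{l\ge1}c_l\sigma^l,\qquad c_l=2\sum_{i\ge2}\big(b_i^{-l}-a_i^{-l}\big)>0,
\]
and the series converges for $|\sigma|<b_2$, so in particular at $\sigma=1$. From $g'(\alpha)=0$ we get $\sum c_l=1$. The Taylor expansions of $J_0$ and $J_1$ give
\[
c_1=\frac{\beta^2}4-\frac{\alpha^2}2=0.778\ldots<\frac45 .
\]
Consequently $\sum c_l\sigma^l\le c_1\sigma+(1-c_1)\sigma^2\le\frac45\sigma+\frac15\sigma^2$, which is the first inequality.

The function $\bar g=2\sqrt\sigma/(1+\sigma)$ satisfies $r\bar g'/\bar g=(1-\sigma)/(1+\sigma)\le rg'/g$. So $g/\bar g$ is nondecreasing. It equals $1$ at $r=\alpha$, which proves the second inequality.
\end{proof}

\subsection{Two pointwise inequalities}

Let $h=J_1/J_0$ on $(0,\alpha)$, and define
\begin{equation}\label{eq:W}
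\vp=1-g^2,\qquad W=-\vp'\,\frac{h'}h,\qquad \tau=\frac54 .
\end{equation}
The function $\vp$ is defined for all $r\geq0$. It is nonnegative and vanishes for $r\ge\alpha$.

\begin{lemma}\label{lem:W}
On $(0,\alpha)$,
\[
W\ge\frac{2g^2}{r^2}\qquad\text{and}\qquad W\,(2\vp+\tau)\ge\frac{4g^4}{r^2}.
\]
\end{lemma}

\begin{proof}
Write $W=2g^2\Pi/r^2$, where $\Pi=(rg'/g)(rh'/h)$. The two claims become
\begin{equation}\label{eq:Pi-claims}
\Pi\ge1\qquad\text{and}\qquad\Pi\,(13-8g^2)\ge8g^2 .
\end{equation}
By \eqref{eq:products},
\[
\frac{rh'}h=1+2\sum_{i\ge1}\Big(\frac{r^2}{j_{0,i}^2-r^2}-\frac{r^2}{j_{1,i}^2-r^2}\Big).
\]
Every term of the sum is positive. Keeping only the first and using $\Lambda>5/2$, we obtain
\[
\frac{rh'}h\ge\frac{1+\sigma}{1-\sigma}-\frac{4\sigma}{5-2\sigma}=\frac{5-\sigma+2\sigma^2}{(1-\sigma)(5-2\sigma)} .
\]
Together with Lemma \ref{lem:g}, this gives
\[
\Pi\ge\frac{25+9\sigma^2+2\sigma^3}{25-10\sigma}
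=1+\frac\sigma5+\sigma^2+\frac{\sigma\,(5-14\sigma+12\sigma^2)}{25-10\sigma}
\ge1+\frac\sigma5+\sigma^2,
\]
because $14^2<4\cdot5\cdot12$. The first claim in \eqref{eq:Pi-claims} follows.

Since $g^2\le4\sigma/(1+\sigma)^2$, the second claim holds as soon as $\Pi\,(13-6\sigma+13\sigma^2)\ge32\sigma$. Now
\begin{multline*}
5\Big[\Big(1+\frac\sigma5+\sigma^2\Big)(13-6\sigma+13\sigma^2)-32\sigma\Big]\\
=(65-177\sigma+121\sigma^2)+\sigma^2(3-17\sigma+65\sigma^2).
\end{multline*}
Both quadratics on the right are positive, because $177^2=31329<31460=4\cdot65\cdot121$ and $17^2<4\cdot3\cdot65$.
\end{proof}

\section{Estimating the Rayleigh quotient}\label{sec:rayleigh}

We now prove Proposition \ref{prop:form}. Both sides of \eqref{eq:form} are continuous on $H^1(\R^2)$, and so is the mean over the circle $r=\alpha$. We may therefore assume that $v$ is smooth and compactly supported.

\subsection{An identity}

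Define
\[
U=\begin{cases}-\vp+\vp'J_0'/J_0&\text{for }r<\alpha,\\ \Lambda-1-r^{-2}&\text{for }r>\alpha,\end{cases}
\qquad\qquad S(f)=\int_{\R^2}\vp|\nabla f|^2+Uf^2 .
\]
The function $U$ is bounded, by \eqref{eq:g-ends}. Outside the disc,
\begin{equation}\label{eq:U-out}
U\ge\Lambda-1-\alpha^{-2}=1.365\ldots>\frac{27}{20}+\frac1{100}\qquad(r>\alpha).
\end{equation}

\begin{lemma}\label{lem:identity}
For $v=v_1+iv_2$,
\[
E_1(v)-E_\Lambda(Gv)=S(v_1)+S(v_2)-4\int_{\R^2}\frac{g^2}{r^2}\,v_1\,\partial_\theta v_2 .
\]
\end{lemma}

\begin{proof}
Pointwise,
\[
|\nabla(Gv)|^2=|\nabla(gv)|^2+\frac{g^2}{r^2}|v|^2+\frac{2g^2}{r^2}\big(v_1\partial_\theta v_2-v_2\partial_\theta v_1\big).
\]
After an integration by parts in $\theta$, the last term contributes $4\int g^2r^{-2}v_1\partial_\theta v_2$. The vector field $g\nabla g$ is Lipschitz by \eqref{eq:g-ends}, so
\[
\int|\nabla(gv)|^2=\int g^2|\nabla v|^2-g\Delta g\,|v|^2 .
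\]
For $r<\alpha$, equation \eqref{eq:g-ode} gives
\[
-g\Delta g+\frac{g^2}{r^2}-\Lambda g^2=2gg'\frac{J_0'}{J_0}-g^2=-1-U .
\]
For $r>\alpha$ the left-hand side is $r^{-2}-\Lambda$, which again equals $-1-U$. Subtracting from $E_1(v)$ gives the identity.
\end{proof}

\subsection{Bounds on each Fourier mode}

For an integer $k\ge0$ and a real function $f(r)$, set
\begin{align*}
S_k(f)&=\int_0^\infty\Big(\vp f'^2+\vp\frac{k^2}{r^2}f^2+Uf^2\Big)r\,dr,\\
T_k(f)&=\int_0^\infty\Big(f'^2+\frac{k^2}{r^2}f^2-f^2\Big)r\,dr .
\end{align*}
These are the forms $S$ and $E_1$ on the $k$th mode. Let $\chi$ be the indicator function of $(\alpha,\infty)$. We extend the function $W$ of \eqref{eq:W} by setting $W=U$ for $r>\alpha$.

\begin{lemma}\label{lem:modes}
Let $f$ be smooth on $[0,\infty)$ with bounded support.
\begin{enumerate}
\item We have $S_0(f)\ge\int_0^\infty\chi Uf^2\,r\,dr$.
\item If $f(\alpha)=0$, then $T_0(f)\ge-\int_0^\infty\chi f^2\,r\,dr$.
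\item If $k\ge1$, $f(0)=0$ and $N=k^2-1$, then
\[
S_k(f)\ge\int_0^\infty\Big(W+\frac{N\vp}{r^2}\Big)f^2\,r\,dr,\qquad
T_k(f)\ge\int_0^\infty\Big(\frac N{r^2}-\chi\Big)f^2\,r\,dr .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
We use the classical ground state substitution. Let $\omega\ge0$ and $y$ be locally Lipschitz on an open interval, and suppose that $r\omega yf^2$ tends to zero at both ends. Expanding $\int\omega(f'-yf)^2r\,dr\ge0$ and integrating by parts gives
\begin{equation}\label{eq:hardy}
\int\omega f'^2\,r\,dr\ge\int\Big[-\omega'y-\omega\Big(y'+\frac yr+y^2\Big)\Big]f^2\,r\,dr .
\end{equation}

First take $y_0=J_0'/J_0$ on $(0,\alpha)$. It satisfies $y_0'+y_0/r+y_0^2=-1$ and has a simple pole at $\alpha$. For $\omega=\vp$, which vanishes to second order at $\alpha$, the bracket in \eqref{eq:hardy} equals $-U$. This proves (1). For $\omega=1$ and $f(\alpha)=0$ the bracket equals $1$, which proves (2).

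Next take
\[
y_1=\frac{J_1'}{J_1}\quad\text{on }(0,\alpha],\qquad y_1=-\frac1r\quad\text{on }[\alpha,\infty).
\]
The two formulas agree at $\alpha$, because $J_1'=J_0-J_1/r$. We have
\[
y_1'+\frac{y_1}r+y_1^2=\frac1{r^2}-1+\chi ,
\]
and the boundary term at the origin vanishes since $f(0)=0$. With $\omega=1$, inequality \eqref{eq:hardy} gives the bound on $T_k$. With $\omega=\vp$, the coefficient of $f^2$ that it gives for $S_k$ on $(0,\alpha)$ is
\[
-\vp'y_1-\vp\Big(\frac1{r^2}-1\Big)+\vp\frac{k^2}{r^2}+U=-\vp'(y_1-y_0)+\frac{N\vp}{r^2}=W+\frac{N\vp}{r^2},
\]
as $y_1-y_0=h'/h$. On $(\alpha,\infty)$ the coefficient is $U=W$.
\end{proof}

\subsection{The coupling term}

\begin{proof}[Proof of Proposition \ref{prop:form}]
Since $1+\tau=9/4$, Lemma \ref{lem:identity} shows that \eqref{eq:form} is equivalent to
\begin{equation}\label{eq:goal}
S(v_1)+S(v_2)+\tau E_1(v_2)-4\int\frac{g^2}{r^2}v_1\partial_\theta v_2-\frac1{100}\int\chi\,(v_1^2+v_2^2)\ge0 .
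\end{equation}
Expand
\[
v_1=p_0+\sum_{k\ge1}(p_k\cos k\theta+\tilde p_k\sin k\theta),\qquad
v_2=q_0+\sum_{k\ge1}(q_k\sin k\theta-\tilde q_k\cos k\theta).
\]
The coefficients with $k\ge1$ vanish at $r=0$, and the hypothesis says that $q_0(\alpha)=0$. The left-hand side of \eqref{eq:goal} equals
\[
2\pi I_0(p_0,q_0)+\pi\sum_{k\ge1}\big(I_k(p_k,q_k)+I_k(\tilde p_k,\tilde q_k)\big),
\]
where
\[
I_k(p,q)=S_k(p)+S_k(q)+\tau T_k(q)-\int_0^\infty\Big(\frac{4kg^2}{r^2}\,pq+\frac\chi{100}(p^2+q^2)\Big)r\,dr .
\]

For $k=0$ there is no coupling. Parts (1) and (2) of Lemma \ref{lem:modes} give $I_0(p_0,q_0)\ge0$, since $U>\tau+\frac1{100}$ for $r>\alpha$ by \eqref{eq:U-out}.

For $k\ge1$, part (3) gives
\[
I_k(p,q)\ge\int_0^\infty\Big(Xp^2+Yq^2-\frac{4kg^2}{r^2}\,pq\Big)r\,dr,
\]
with
\[
X=W+\frac{N\vp}{r^2}-\frac\chi{100},\qquad Y=X+\frac{\tau N}{r^2}-\tau\chi .
\]
It suffices to check that $X,Y\ge0$ and $XY\ge4k^2g^4/r^4=4(1+N)g^4/r^4$.

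For $r<\alpha$, both $X$ and $Y$ are at least $W\ge0$, and Lemma \ref{lem:W} gives
\begin{equation}\label{eq:inside}
XY\ge W^2+\frac N{r^2}\,W(2\vp+\tau)\ge\frac{4g^4}{r^4}+\frac{4Ng^4}{r^4}.
\end{equation}
For $r>\alpha$ we have $g=1$. By \eqref{eq:U-out}, $X\ge\frac{27}{20}$ and $Y\ge\frac1{10}+\frac{5N}{4r^2}$. Hence
\begin{equation}\label{eq:outside}
XY\ge\frac{27}{200}+\frac{27}{16}\,\frac N{r^2}\ge\frac4{r^4}+\frac{4N}{r^4},
\end{equation}
because $4/\alpha^4<0.12$ and $4/\alpha^2<0.7$. This proves \eqref{eq:goal}.
\end{proof}

Theorem \ref{thm:main} is now proved in $\R^2$. The inequality $\lambda_{m+1}\le\Lambda\lambda_m$ also holds for $-\Delta+V$ with any bounded potential $V\ge0$. Indeed $|G|\le1$, so \eqref{eq:form} remains true when $\int V|f|^2$ is added to each form $E_\lambda(f)$.

\section{Heuristic argument}\label{sec:heuristic}

This section is not used in any proof. It explains why \eqref{eq:form} treats the real and imaginary parts differently.

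When $m=1$, the function $v$ can be taken real. The coupling term in Lemma \ref{lem:identity} then vanishes, and one only needs $S\ge0$. When $m\ge2$, the determinant forces us to allow complex $v$, and the coupling term measures the angular momentum of $v$ about the center. The natural inequality $E_\Lambda(Gv)\le E_1(v)$ is then false. For $v=f(r)e^{ik\theta}$ supported in $r>\alpha$,
\[
E_\Lambda(Gv)-E_1(v)=\int\Big(\frac{2k+1}{r^2}+1-\Lambda\Big)|f|^2,
\]
which is positive for large $k$.

One could pay for the angular momentum by putting more weight on $E_1(v)$. This would lose the sharp constant, because the eigenfunction of the disc is not a critical point of $E_1$ on $H^1(\R^2)$. However, that eigenfunction is real after a change of phase, while angular momentum needs both a real and an imaginary part. So the extra weight $\tau$ can be placed on the imaginary part alone, where it costs nothing in the extremal case.

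The weight must be large enough to control the high modes near the circle $r=\alpha$. It must also be smaller than the value of $U$ outside that circle. The estimates of Section \ref{sec:shape} show that both requirements can be met.

\section{The hyperbolic plane}\label{sec:hyperbolic}

Let $\Omega\subset\Ho^2$, and rescale the metric so that $\lambda_m=1$. The curvature becomes $-\kappa^2$ for some $\kappa>0$. In geodesic polar coordinates the metric is $dr^2+s^2d\theta^2$, with $s=\kappa^{-1}\sinh\kappa r\ge r$. We keep the Euclidean functions $g,\vp,U,W,y_0,y_1$ of $r$, and we compute $E_\lambda$ with the hyperbolic metric. It remains to check the two propositions.

\subsection{The center}

In the Poincar\'e disc, let $\Phi_a(x)=(x-a)/(1-\bar ax)$ and
\[
G_a(x)=g\big(\operatorname{dist}(a,x)\big)\frac{\Phi_a(x)}{|\Phi_a(x)|},\qquad G_a(a)=0.
\]
This is $g(r)e^{i\theta}$ in polar coordinates at $a$, and it is continuous in $(a,x)$. As $|a|\to1$, the function $G_a+a/|a|$ tends to zero uniformly on $\Omega$. The proof of Proposition \ref{prop:center} therefore applies, with a circle $|a|=\rho$ close to the unit circle.

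\subsection{The inequality between quadratic forms}

Put
\[
\ve=\frac{s'}s-\frac1r,\qquad\delta=\frac1{r^2}-\frac1{s^2}.
\]
Then $\ve'=\delta$ and $\ve^2+2\ve/r=\kappa^2-\delta$. Also $0\le\delta\le\kappa^2/3$, by the elementary inequality $x^{-2}-\sinh^{-2}x\le\frac13$.

The hyperbolic Laplacian of $g$ is the Euclidean one plus $\ve g'$. So Lemma \ref{lem:identity} holds with $g^2/s^2$ in the coupling term, and with $U$ replaced by
\[
U_\kappa=U+\ve gg'+\delta g^2\ge U-\tfrac12\ve\vp' .
\]
The forms $S_k$ and $T_k$ now contain $U_\kappa$, the angular term $k^2/s^2$ and the measure $s\,dr$.

We apply the analogue of \eqref{eq:hardy} to $\hat y=y-\ve/2$. A direct computation gives
\[
\hat y'+\frac{s'}s\hat y+\hat y^2=y'+\frac yr+y^2-\frac{\kappa^2+\delta}4 .
\]
Hence
\begin{equation}\label{eq:hardy-hyp}
\int\omega f'^2\,s\,dr\ge\int\Big[-\omega'y-\omega\Big(y'+\frac yr+y^2\Big)+\frac{\ve\omega'}2+\omega\,\frac{\kappa^2+\delta}4\Big]f^2\,s\,dr .
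\end{equation}
The term $\ve\omega'/2$ vanishes when $\omega=1$. When $\omega=\vp$, it cancels the term $-\ve\vp'/2$ in the lower bound for $U_\kappa$. The last term in the bracket is nonnegative, so parts (1) and (2) of Lemma \ref{lem:modes} persist.

For $k\ge1$ we write
\[
\frac{k^2}{s^2}=\frac1{r^2}+\frac N{s^2}-\delta .
\]
The loss $-\omega\delta$ is absorbed by the last term of \eqref{eq:hardy-hyp}, since $3\delta\le\kappa^2$. Part (3) therefore holds with $N/s^2$ in place of $N/r^2$.

Since $s\ge r$, Lemma \ref{lem:W} gives $W\ge2g^2/s^2$ and $W(2\vp+\tau)\ge4g^4/s^2$ for $r<\alpha$. For $r>\alpha$ we have $s>\alpha$. Thus \eqref{eq:inside} and \eqref{eq:outside} hold with $s$ in place of $r$, which is what the new coupling term requires. Proposition \ref{prop:form} follows, and so does \eqref{eq:conclusion}.

If $\Omega$ is connected and equality holds, then $\Omega\subset\{r<\alpha\}$, as in Section \ref{sec:sketch}. But \eqref{eq:hardy-hyp} with $\omega=1$ and $y=y_0$ shows that this disc has first eigenvalue at least $1+\kappa^2/4$. This contradicts $\lambda_1(\Omega)\le\lambda_m(\Omega)=1$, and completes the proof of Theorem \ref{thm:main}.

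\section{Higher dimensions}\label{sec:higher}

For the fundamental gap there is no coupling term, and the argument works in all dimensions and in variable curvature. In this section $s=\kappa^{-1}\sinh\kappa r$, or $s=r$ if $\kappa=0$, and $\lambda=\lambda_1(\Omega)$. McKean's inequality \cite{Mc} and strict domain monotonicity give $\lambda>(n-1)^2\kappa^2/4$. So the ball $B$ of Theorem \ref{thm:hadamard} exists. Let $R$ be its radius.

\subsection{The model ball}

Let $J(r)>0$ be the first eigenfunction of $B$. It is decreasing, since $(s^{n-1}J')'=-\lambda s^{n-1}J$. Let $\mu$ be the lowest eigenvalue of $B$ among functions whose angular part is a spherical harmonic of degree one, and let $Z(r)>0$ be the corresponding radial factor.

It is well known that $\mu=\lambda_2(B)$. Indeed, higher degrees give larger eigenvalues. The derivative of the second radial eigenfunction solves the degree one equation and vanishes at some radius in $(0,R)$, so its eigenvalue also exceeds $\mu$.

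We now let $g=Z/J$ on $[0,R]$, normalized by $g(R)=1$, and $g=1$ for $r\ge R$. As in Section \ref{sec:test}, $g(0)=0$ and $g'(R)=0$. On $(0,R)$,
\begin{equation}\label{eq:g-n}
\big(s^{n-1}J^2g'\big)'=\Big(\frac{n-1}{s^2}-(\mu-\lambda)\Big)s^{n-1}J^2g .
\end{equation}
The function $s^{n-1}J^2g'$ vanishes at $0$ and at $R$. The first factor on the right of \eqref{eq:g-n} is strictly decreasing, so it must change sign in $(0,R)$, from positive to negative. We conclude that
\begin{equation}\label{eq:g-n-facts}
g'\ge0,\qquad\text{and}\qquad\mu-\lambda>\frac{n-1}{s^2}\quad\text{for }r\ge R .
\end{equation}
In particular $\vp=1-g^2\ge0$.

\subsection{The proof of Theorem \ref{thm:hadamard}}

Let $u$ be the first eigenfunction of $\Omega$, and let $F(r)=\int_0^rg$. The function
\[
a\longmapsto\int_\Omega F\big(\operatorname{dist}(a,x)\big)u(x)^2\,dx
\]
is $C^1$ on $M$ and tends to infinity at infinity. Let $a$ be a minimum point, and put $r=\operatorname{dist}(a,\cdot)$. Let $\xi_1,\dots,\xi_n$ be the components of $r^{-1}\exp_a^{-1}$ in an orthonormal basis of $T_aM$. The vanishing of the gradient at $a$ says that each function $w_i=g(r)\xi_iu$ is orthogonal to $u$.

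We have $\sum\xi_i^2=1$. The Rauch and Laplacian comparison theorems give
\[
\sum_i|\nabla\xi_i|^2\le\frac{n-1}{s^2},\qquad\Delta r\ge(n-1)\frac{s'}s .
\]
Let $y=J'/J\le0$ on $(0,R)$. Since $g'\ge0$, equation \eqref{eq:g-n} yields
\[
-g\Delta g+\frac{n-1}{s^2}g^2-\mu g^2\le-\vp'y-\lambda g^2\qquad\text{for }r<R .
\]
The computation of Lemma \ref{lem:identity}, together with $E_\lambda(u)=0$, now gives
\begin{equation}\label{eq:n-identity}
-\sum_iE_\mu(w_i)\ge\int_{r<R}\Big(\vp|\nabla u|^2+(\vp'y-\lambda\vp)u^2\Big)+\int_{r>R}\Big(\mu-\lambda-\frac{n-1}{s^2}\Big)u^2 .
\end{equation}
The second integral is nonnegative by \eqref{eq:g-n-facts}.

For the first integral, $y\le0$ implies $y'+y\Delta r+y^2\le-\lambda$. The vector field $\vp y\nabla r$ is Lipschitz and vanishes on $r=R$. Hence
\begin{align*}
0\le\int_{r<R}\vp\,|\nabla u-yu\nabla r|^2&=\int_{r<R}\vp|\nabla u|^2+\big(\vp'y+\vp(y'+y\Delta r+y^2)\big)u^2\\
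&\le\int_{r<R}\vp|\nabla u|^2+(\vp'y-\lambda\vp)u^2 .
\end{align*}
So \eqref{eq:n-identity} gives $\sum_iE_\mu(w_i)\le0$. The $w_i$ lie in $H^1_0(\Omega)$, are orthogonal to $u$, and are not all zero. Therefore $\lambda_2(\Omega)\le\mu=\lambda_2(B)$. \qed

\end{document}
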